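\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Rg}{{\mathcal R}}
\newcommand{\Sp}{{\mathcal S}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{On the $A_p$ exponent of the Carleson operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $1<p<\infty$ the norm of the Carleson operator on $L^p(w)$ is at most
$c(p)[w]_{A_p}^{\max(1,\frac1p+\frac1{p-1})}$, and at most $cpp'[w]_{A_1}$.
The second bound is optimal both in $p$ and in $[w]_{A_1}$. The first is optimal for
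$p\ge\frac{3+\sqrt5}2$. Lowering its exponent at any smaller $p$ would imply a.e. convergence of
Fourier series in $L(\log L)^{\beta}$ for some $\beta<1$.
\end{abstract}

\maketitle

\section{Introduction}
Let $H$ be the Hilbert transform, and write $e(t)={\rm e}^{2\pi it}$. The Carleson operator is
$$\C f(x)=\sup_{\xi\in\mathbb R}|H(e(\xi\cdot)f)(x)|.$$
Its boundedness on $L^p$, $1<p<\infty$, is the theorem of Carleson \cite{C} and Hunt \cite{H}; for other
proofs see \cite{F,LT,FK}. Hunt and Young \cite{HY} extended it to $L^p(w)$ with $w\in A_p$.

We study how the norm of $\C$ depends on the weight. Denote by $\av f_I$ the mean of $f$ over an
interval $I$, and by $M$ the Hardy--Littlewood maximal operator. With $\sigma=w^{1-p'}$, put
$$[w]_{A_p}=\sup_I\av w_I\av\sigma_I^{p-1},\quad [w]_{A_1}=\Big\|\frac{Mw}w\Big\|_{\infty},\quad
[w]_{A_\infty}=\sup_I\frac{\av{M(w\chi_I)}_I}{\av w_I}.$$
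For the Hilbert transform the sharp estimates are
\begin{equation}\label{hilb}
\|H\|_{L^p(w)}\le cpp'[w]_{A_1},\qquad \|H\|_{L^p(w)}\le c(p)[w]_{A_p}^{\max(1,\frac1{p-1})},
\end{equation}
see \cite{LOP1,LOP2} and \cite{P2}. Since $\C f\ge|Hf|$, nothing better can hold for $\C$.
The best estimates for $\C$ in the literature are the following.

\vskip 2mm\noindent
{\bf Theorem A.} For $1<p<\infty$,
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\|\C\|_{L^p(w)}\le cp(p')^2\log\log({\rm e}^{\rm e}+p')\,[w]_{A_1}$;
\item $\|\C\|_{L^p(w)}\le c(p)[w]_{A_p}^{\max(p',\frac2{p-1})}$.
\end{enumerate}
\vskip 2mm

Lerner \cite{L} proved (i), and also (ii) with an extra factor $\log\log({\rm e}^{\rm e}+[w]_{A_p})$;
see also Di Plinio--Lerner \cite{DL}. That factor was removed by Di Plinio and Fragkos \cite{DF}
by means of a sparse bound with constant $O(p')$. Our main result improves the powers in both parts.

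\begin{theorem}\label{main}
Let $1<p<\infty$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For $w\in A_1$, with an absolute constant $c$,
$$\|\C\|_{L^p(w)}\le cpp'[w]_{A_1}.$$
\item For $w\in A_p$ and $\sigma=w^{1-p'}$,
$$\|\C\|_{L^p(w)}\le c(p)[w]_{A_p}^{\frac1p}\Big([w]_{A_\infty}^{\frac1{p'}}+[\sigma]_{A_\infty}\Big).$$
\end{enumerate}
\end{theorem}

As $[w]_{A_\infty}\le c[w]_{A_p}$ and $[\sigma]_{A_\infty}\le c[w]_{A_p}^{1/(p-1)}$, part (ii) has the
following consequence.

\begin{cor}\label{cor}
For $1<p<\infty$ and $w\in A_p$,
$$\|\C\|_{L^p(w)}\le c(p)[w]_{A_p}^{\max\big(1,\frac1p+\frac1{p-1}\big)}.$$
\end{cor}

\begin{remark}
This exponent is smaller than the one in Theorem A for every $p$. For $p\ge p_0=\frac{3+\sqrt5}2$ it
equals $1$ and is optimal. For $p<p_0$ it exceeds the exponent in (\ref{hilb}) by less than $1$, so
the ratio of the two tends to $1$ as $p\to1$. We do not determine the optimal exponent for $p<p_0$.
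Section 6 shows what a further improvement would entail.
\end{remark}

\begin{remark}
Part (i) is the same as the first estimate in (\ref{hilb}), and hence is optimal. It was conjectured in
\cite[Section 4]{L} that $\|\C\|_{L^p}$ grows like $(p-1)^{-2}$ as $p\to1$, which would force the $A_p$
exponent to be at least $\frac2{p-1}$. Theorem \ref{main} shows that the true growth is $(p-1)^{-1}$,
and that the exponent is less than $\frac2{p-1}$ for all $p<3$.
\end{remark}

\begin{remark}
The sparse bound of \cite{DF} uses $L^s$ averages and pays the factor $s'$ on every interval. We show
that $s'$ can be replaced by coefficients $1+\lambda_Q$, where the $\lambda_Q$ satisfy two Carleson
packing conditions with constant $s'$ (Theorem \ref{sparse}). The first condition rests on the exponential
integrability of the adjoint of a linearized Carleson operator (Theorem \ref{exp}). That estimate also
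implies a.e. convergence of Fourier series in $L\log L$, a result of the recent preprint \cite{O}.
We share with \cite{O} the use of a Haar shift model, but we use neither its results nor its entropy
method. Our argument is of John--Nirenberg type, with a functional that combines the Wiener algebra
norm and the $L^2$ norm.
\end{remark}

Section 2 introduces the dyadic model. The exponential estimate is proved in Section 3, the sparse
bound in Section 4, and Theorem \ref{main} in Section~5. Section 6 relates the case $p<p_0$ to Fourier
series near $L^1$.

We write $A\lesssim B$ if $A\le cB$ with an absolute constant $c$; in Sections 5.2 and 6 the constant may
depend on the exponents. Also, $\av f_{s,I}=\av{|f|^s}_I^{1/s}$ and $g(I)=\int_Ig$.

\section{A dyadic model}
\subsection{Reduction to Haar shifts}
Fix a half-open interval $Q_0$ and an integer $K\ge1$. For $0\le k\le K$ let $\D_k$ be the partition of
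$Q_0$ into $4^k$ equal intervals, and let $\D=\bigcup_k\D_k$. The \emph{level} of $I\in\D_k$ is $k(I)=k$,
and $I_k(x)$ is the interval of level $k$ containing $x$. Intervals of level less than $K$ are called
\emph{inner}; each has four children. Adapted sequences, martingales and stopping times refer to $(\D_k)$.

For each inner $I$ let $a_I,b_I$ be real functions supported in $I$, bounded by $1$, constant on the
children of $I$, and of mean zero. We call these data a \emph{model}. Set
$$\K_k(x,y)=\sum_{I\in\D_k}\frac{b_I(x)a_I(y)}{|I|},\quad
T_k^\xi f(x)=\int\K_k(x,y)e(\xi(x-y))f(y)\,dy.$$
Given a finite set $\Xi\subset\mathbb R$, define for $x\in Q\in\D$
$$\C_Qf(x)=\max_{\xi\in\Xi}\ \max_{k(Q)\le k'\le k''\le K}\Big|\sum_{k'\le k<k''}T_k^\xi f(x)\Big|.$$
No constant below depends on the model or on $\Xi$. In unweighted estimates we may therefore
take $Q_0=[0,1)$.

\begin{lemma}\label{red}
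Let $w\in A_p$. If $\|\C_{Q_0}f\|_{L^p(Q_0,w)}\le B\|f\|_{L^p(Q_0,w)}$ for all models, all $\Xi$ and all
bounded $f$, then $\|\C\|_{L^p(w)}\lesssim B$.
\end{lemma}

\begin{proof}
This is Petermichl's averaging \cite{P1}. Let $a$ and $b$ take the values $(1,1,-1,-1)$ and $(1,-1,-1,1)$
on the quarters of $[0,1)$, and let $a_I,b_I$ be their affine copies. The function
$\gamma(v)=\int b(z+v)a(z)\,dz$ is odd, and $\int_0^\infty\gamma=-\frac18$. Averaging
$\sum_Ib_I(x)a_I(y)/|I|$ over the translates of a partition of $\mathbb R$ into intervals of length $t$
gives $\gamma_t(x-y)=t^{-1}\gamma((x-y)/t)$. For $f\in C_c^\infty$,
$$\int_{4^{1-m}}^{4^{m+1}}\gamma_t*f\,\frac{dt}t\to-\frac\pi8Hf\quad\text{pointwise as }m\to\infty.$$
The left side is $\log4$ times an average of direct sums of operators $\sum_kT_k^0$, with $K=2m$ and
$4^m\le|Q_0|\le4^{m+1}$. Apply this to $e(-\xi\cdot)f$, $\xi\in\Xi$, and use Minkowski's inequality and
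Fatou's lemma. It remains to let $\Xi$ increase to $\mathbb Q$ and to use density.
\end{proof}

\subsection{Auxiliary estimates}
Let $T_Q^\#$ denote $\C_Q$ for $\Xi=\{0\}$. The functions $T_k^0\phi$ are martingale differences, and on
$I\in\D_k$ they are bounded by the mean of the modulus of the corresponding martingale difference
of $\phi$. Hence the Burkholder--Gundy and John--Nirenberg inequalities (see \cite{Ga}) give, for $1<q<\infty$,
\begin{equation}\label{mart}
\|T_Q^\#\phi\|_{L^q(Q)}\le c_q\|\phi\|_{L^q(Q)},\qquad
\int_Q\exp\Big(\frac{cT_Q^\#\phi}{\|\phi\|_\infty}\Big)\lesssim|Q|.
\end{equation}
For a sequence $(X_k)$ in a normed space let
$$\V(X)=\max_{k_0<k_1<\cdots}\Big(\sum_i\|X_{k_{i+1}}-X_{k_i}\|^3\Big)^{1/3}.$$
L\'epingle's inequality \cite{Le} says that $\|\V(X)\|_q\le c_q\|X_K\|_q$ for scalar martingales and
$1<q<\infty$.

For an inner interval $I$ put
$$S_I(\phi,\eta)=\max\big\{|\av{\phi\,e(-\eta\cdot)}_J|:J\text{ is a child of }I\big\}.$$
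If $x\in I\in\D_k$, then
\begin{equation}\label{single}
|T_k^\eta\phi(x)|\le S_I(\phi,\eta),\quad
|T_k^\xi\phi(x)-T_k^\eta\phi(x)|\le2\pi|\xi-\eta||I|\av\phi_{1,I}.
\end{equation}
For $x\in P\in\D$ and $t>0$, let $W_P(\phi,\eta,t)(x)$ be the maximum of
$|\sum_{k'\le k<k''}T_k^\eta\phi(x)|$ over those $k(P)\le k'\le k''\le K$ for which
$S_{I_k(x)}(\phi,\eta)\le t$ whenever $k(P)\le k<k''$. Then
\begin{equation}\label{W}
\int_P\exp\big(cW_P(\phi,\eta,t)/t\big)\lesssim|P|.
\end{equation}
Indeed, we may assume that $P$ is inner and $S_P(\phi,\eta)\le t$. Replace $\phi\,e(-\eta\cdot)$ by its mean on
each maximal $J\subset P$ that has level $K$ or satisfies $S_J(\phi,\eta)>t$. The resulting function
$\psi$ is bounded by $t$ on $P$, and $W_P\le T_P^\#\psi$.

The next lemma is a variant of Carleson's selection of large local Fourier coefficients \cite{C}.

\begin{lemma}\label{select}
Let $Q$ be inner, $\phi\in L^2(Q)$ and $t>0$. There is a finite list of pairs $(P,\eta_P)$, with
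$P\subset Q$ inner and with repetitions allowed, such that
$\sum_P|P|\le4t^{-2}\|\phi\|_{L^2(Q)}^2$ and
$$S_I(\phi,\eta)\le t+t\sum_{P\supset I}\min\Big(1,\frac4{|I||\eta-\eta_P|}\Big)$$
for all inner $I\subset Q$ and all $\eta\in\mathbb R$.
\end{lemma}

\begin{proof}
Start with $\rho=\phi$, and go through the intervals $J\subsetneq Q$ in order of increasing level.
As long as $z=\av{\rho\,e(-\eta\cdot)}_J$ satisfies $|z|>t$ for some $\eta$, subtract
$t\frac z{|z|}e(\eta\cdot)\chi_J$ from $\rho$, and record the parent of $J$ together with $\eta$. Each step
lowers $\|\rho\|_{L^2(Q)}^2$ by $(2t|z|-t^2)|J|\ge t^2|J|$, which proves the first assertion.

When a child $J$ of $I$ has been processed, $|\av{\rho\,e(-\eta\cdot)}_J|\le t$ for all $\eta$. At that
moment $\phi-\rho$ is on $J$ a sum of exponentials recorded with $P\supset I$. The second assertion follows
from $|\av{e(u\cdot)}_J|\le\min(1,1/(|u||J|))$.
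\end{proof}

Finally, let $\|V\|_{A(J)}$ be the infimum of the total variations of the measures $\mu$ such that
$V(y)=\int e(\lambda y)\,d\mu(\lambda)$ on $J$. This norm dominates $\sup_J|V|$, is invariant under
modulations, and does not increase when $J$ shrinks. Extending $V$ by reflection to a periodic
function and using Parseval's identity, we get
\begin{equation}\label{sob}
\|V\|_{A(J)}\lesssim\av V_{2,J}+|J|\av{V'}_{2,J}.
\end{equation}
The Fourier coefficients of $V$ on $[0,1)$ satisfy
\begin{equation}\label{weak}
\#\{m\in\mathbb Z:|\widehat V(m)|>t\}\lesssim t^{-1}\|V\|_{A([0,1))}.
\end{equation}
This follows from the weak type $(1,1)$ of the discrete Hilbert transform, because
$$\int_0^1e((\lambda-m)y)\,dy=\frac{e(\lambda)-1}{2\pi i(\lfloor\lambda\rfloor+\frac12-m)}
+O\big((1+|\lambda-m|)^{-2}\big).$$

\section{An exponential estimate for the adjoint operator}
Throughout this section $Q_0=[0,1)$, $|g|\le1$, $\xi:Q_0\to\Xi$, and $\Delta(x)\subset[0,K)$ is a set
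of consecutive integers. All these depend measurably on $x$. Put
$$h_k(y)=\int\K_k(x,y)e(\xi(x)(y-x))g(x)\chi_{\{k\in\Delta(x)\}}\,dx.$$
Note that $|h_k|\le1$. For $y\in Q\in\D$ let $h_Q^*(y)=\max_k|\sum_{k(Q)\le i<k}h_i(y)|$.

\begin{theorem}\label{exp}
For all $Q\in\D$ and $t>0$,
$$|\{y\in Q:h_Q^*(y)>t\}|\le2{\rm e}^{-ct}|Q|.$$
\end{theorem}

For suitable $g,\xi,\Delta$ we have $\int_Q\C_Qf\le\int_Q|f|h_Q^*$. The duality between $\exp L$ and
$L\log L$, and Stein's characterization of $L\log L$ \cite{S}, therefore give the following.

\begin{cor}\label{llogl}
For $Q\in\D$ and $1<s\le2$,
$$\int_Q\C_Qf\lesssim\int_QM(f\chi_Q)\lesssim s'\av f_{s,Q}|Q|.$$
\end{cor}

The proof of Theorem \ref{exp} uses products of the $h_k$ with polynomials
\begin{equation}\label{U}
U(y)=\sum_{m\in\Lambda}c_me(my),\qquad\Lambda\subset\mathbb Z,\quad\#\Lambda=n,\quad|c_m|\le1.
\end{equation}
We call $\Lambda$ \emph{$d$-separated} if any two of its points are at distance at least $d$.

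\subsection{A decomposition by density}
Sorting scales by the density of the linearizing function goes back to Fefferman \cite{F} and
Lacey--Thiele \cite{LT}. We need to control the resulting pieces in the Wiener norm as well as in $L^2$.

\begin{lemma}\label{dens}
Let $U$ be as in (\ref{U}), with $\Lambda$ being $4^K$-separated. There is a finite decomposition
$U\sum_{i<k}h_i=\sum_{j\ge0}Z_k^j$, $0\le k\le K$, with $Z_0^j=0$, and there are adapted sequences
$(X_k^j)_k$ with values in normed spaces, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\|Z_{k'}^j-Z_k^j\|_{A(J)}\le\|X_{k'}^j-X_k^j\|$ on $J$ whenever $k\le k'$ and $J\in\D_{k'}$;
\item $\int\V(X^j)\lesssim2^{j/128}n$;
\item $\|Z_\vartheta^j\|_2\lesssim2^{-j/4}\sqrt n$ for every stopping time $\vartheta\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Steps 1--4 we fix a set $E\subset[0,1)$ of positive measure and a measurable function
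$\zeta:E\to\mathbb R$ with finitely many values.

\smallskip\noindent{\it Step 1: selection.}
For inner $I$ let $E(I,\eta)=\{x\in E\cap I:|\zeta(x)-\eta|\le1/|I|\}$. Call $(I,\eta)$ \emph{$j$-heavy} if
$|E(I,\eta)|>4^{-j}|I|$. Going through the levels in increasing order, select $j$-heavy pairs as long as
their sets $E(I,\eta)$ can be kept pairwise disjoint. The selected family ${\mathcal T}_j$ satisfies
\begin{equation}\label{count}
\sum_{(I,\eta)\in{\mathcal T}_j}|I|\le4^j|E|.
\end{equation}
Say that $(J,\eta)$ is \emph{$r$-close to ${\mathcal T}_j$} if some $(I,\eta')\in{\mathcal T}_j$ satisfies
$I\supset J$ and $|\eta-\eta'|\le r/|J|$. Every $j$-heavy pair is $2$-close to ${\mathcal T}_j$.

For $x\in E$ let $\kappa_j(x)$ be the least $k<K$ for which $(I_k(x),\zeta(x))$ is $2^{j+1}$-close to
${\mathcal T}_j$, and let $\kappa_j(x)=K$ if there is none. Then $\kappa_0=K$, and $\kappa_j=0$ a.e. for large $j$.
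The members of ${\mathcal T}_j$ are $2$-close to ${\mathcal T}_{j+1}$, so $\kappa_{j+1}\le\kappa_j$.

We claim that for every inner $P$ and every $\eta$,
\begin{equation}\label{light}
\int_{\{x\in E\cap P:\,\kappa_j(x)>k(P)\}}\min\Big(1,\frac{4^{\kappa_j(x)}}{|\zeta(x)-\eta|}\Big)dx
\lesssim2^{-j}|P|.
\end{equation}
We may assume $j\ge1$. Put $R=2^{j+1}$, and let $E'$ be the part of the domain of integration where
$|\zeta(x)-\eta|\le\frac R44^{\kappa_j(x)-1}$. Outside $E'$ the integrand is at most $16/R$.

Call an inner interval $J\subset P$ \emph{free} if $(J,\eta)$ is not $\frac{3R}4$-close to ${\mathcal T}_j$.
The ancestors within $P$ of a free interval are free. If $J$ is free, no pair $(J,\eta')$ with
$|\eta'-\eta|\le\frac R{4|J|}$ is $j$-heavy, and hence
$$\big|\{x\in E\cap J:|\zeta(x)-\eta|\le\tfrac R{4|J|}\}\big|\le\tfrac R44^{-j}|J|.$$
For $x\in E'$ the interval $I_{\kappa_j(x)-1}(x)$ is free. So $x$ lies in the last set when $J$ is the
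smallest free interval containing $x$. Let $J'$ be the child of this $J$ that contains $x$. Distinct
intervals $J'$ are disjoint, and $|E'\cap J'|\le R4^{-j}|J'|$. Thus $|E'|\le R4^{-j}|P|$, and (\ref{light}) follows.

\smallskip\noindent{\it Step 2: the pieces.}
Fix $j\ge0$ and put $\Delta_j(x)=\Delta(x)\cap[\kappa_{j+1}(x),\kappa_j(x))$. For $|F|\le\chi_E$ define
$$z_k^j[F](y)=\int_E\K_k(x,y)e(\zeta(x)(y-x))F(x)\chi_{\{k\in\Delta_j(x)\}}\,dx.$$
Write ${\mathcal T}_{j+1}=\{(I_\nu,\eta_\nu)\}$. Split $\{\kappa_{j+1}<K\}$ into disjoint sets $E_\nu$ such that
$I_{\kappa_{j+1}(x)}(x)\subset I_\nu$ and $|\zeta(x)-\eta_\nu|\le2^{j+2}4^{\kappa_{j+1}(x)}$ for $x\in E_\nu$.
Call $k\in\Delta_j(x)$ \emph{early} if $k\le\kappa_{j+1}(x)+j$, and \emph{late} otherwise. Each $x$ has at most
$j+1$ early levels, and
\begin{equation}\label{late}
\sum_{k\text{ late}}4^{-k}|\zeta(x)-\eta_\nu|\le2^{1-j}\qquad(x\in E_\nu).
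\end{equation}

\smallskip\noindent{\it Step 3: the Wiener norm.}
Replacing $\zeta(x)$ by $\eta_\nu$ at the late levels, we write
$z_k^j[F]=\sum_\nu e(\eta_\nu\cdot)d_{\nu,k}+\rho_k$, where
$$d_{\nu,k}(y)=\int_{E_\nu}\K_k(x,y)e(-\eta_\nu x)F(x)\chi_{\{k\text{ is late for }x\}}\,dx.$$
For $x\in E_\nu$ let $\varepsilon_k(x)=1$ if $k$ is early and $\varepsilon_k(x)=4^{-k}|\zeta(x)-\eta_\nu|$ if $k$ is
late. In all other cases let $\varepsilon_k(x)=0$. By (\ref{sob}),
$$\|\rho_k\|_{A(I_{k+1}(y))}\le r_k(y):=C\av{\varepsilon_k}_{I_k(y)},$$
and $\sum_k\int r_k\lesssim(j+1)|E|$ by (\ref{late}).

The sums $m_{\nu,k}=\sum_{i<k}d_{\nu,i}$ form a martingale supported in $I_\nu$, and
$|\int m_{\nu,K}\phi|\le\int_{E_\nu}T_{Q_0}^\#\phi$. So (\ref{mart}) gives
$\|m_{\nu,K}\|_q\le c_q|E_\nu|^{1/q}$. Take $q'=256$. By the inequalities of L\'epingle and H\"older and
by (\ref{count}),
$$\sum_\nu\int\V(m_\nu)\lesssim\sum_\nu|I_\nu|^{1/q'}|E_\nu|^{1/q}\lesssim2^{j/128}|E|.$$
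Let $X_k=\big((m_{\nu,k})_\nu,\sum_{i<k}r_i\big)$, with the $\ell^1$ norm. We have shown that
\begin{equation}\label{scA}
\Big\|\sum_{k\le i<k'}z_i^j[F]\Big\|_{A(J)}\le\|X_{k'}-X_k\|\ \text{ on }J\in\D_{k'},\quad
\int\V(X)\lesssim2^{\frac j{128}}|E|.
\end{equation}

\smallskip\noindent{\it Step 4: the $L^2$ norm.}
We show that for every stopping time $\vartheta\le K$,
\begin{equation}\label{scB}
\Big\|\sum_{k<\vartheta}z_k^j[F]\Big\|_2\lesssim2^{-j/4}|E|^{1/2}.
\end{equation}
Stopping amounts to replacing some of the $a_I$ by $0$, which does not affect Step 1. So we may take
$\vartheta=K$. By duality, it suffices to prove that
\begin{equation}\label{dual}
\int_E\Big|\sum_{k\in\Delta_j(x)}T_k^{\zeta(x)}\phi(x)\Big|dx\lesssim2^{j/4}t_0|E|,\qquad
t_0=\frac{2^{-j/2}\|\phi\|_2}{|E|^{1/2}}.
\end{equation}
For $x\in E$ put, with $\sup\emptyset=0$,
$$Y(x)=\sup\big\{S_{I_k(x)}(\phi,\eta):k<\kappa_j(x),\ |\eta-\zeta(x)|\le4^{\kappa_j(x)}\big\}.$$
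Apply Lemma \ref{select} to $Q_0,\phi,t$. If $Y(x)>2t$, then
$$\sum_{P\ni x,\ k(P)<\kappa_j(x)}\min\Big(1,\frac{4^{\kappa_j(x)}}{|\zeta(x)-\eta_P|}\Big)\gtrsim1.$$
By (\ref{light}), this happens on a set of measure $\lesssim2^{-j}t^{-2}\|\phi\|_2^2$. Hence
$$|\{Y>t\}|\lesssim|E|\min(1,t_0/t)^2,\qquad\int_EY\lesssim t_0|E|.$$

By (\ref{single}), the early levels contribute at most $(j+1)\int_EY$ to (\ref{dual}). By (\ref{single}) and
(\ref{late}), replacing $\zeta(x)$ by $\eta_\nu$ at the late levels costs
$\lesssim2^{-j}\int_EM\phi\lesssim t_0|E|$.

If $x\in E_\nu$ has a late level, then $|\zeta(x)-\eta_\nu|\le4^{\kappa_j(x)}$ by (\ref{late}). Therefore
$|\sum_{k\text{ late}}T_k^{\eta_\nu}\phi(x)|\le W_{I_\nu}(\phi,\eta_\nu,t)(x)$ for all $t\ge Y(x)$, and the sum
vanishes if $Y(x)=0$. By H\"older's inequality, (\ref{W}) and (\ref{count}), its integral over
$\{t/2<Y\le t\}$ is at most a constant times
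$$|\{Y>t/2\}|^{7/8}\Big(\sum_\nu t^8|I_\nu|\Big)^{1/8}\lesssim2^{j/4}|E|\,t\min(1,t_0/t)^{7/4}.$$
Summation over $t\in2^{\mathbb Z}$ gives (\ref{dual}).

\smallskip\noindent{\it Step 5: summation over frequency blocks.}
For $l\in\mathbb Z$ let $E^l$ be the set of $x$ for which $\xi(x)+m\in[l4^K,(l+1)4^K)$ with some
$m\in\Lambda$. By separation this $m$ is unique, and we set $\zeta_l(x)=\xi(x)+m$ and
$F_l(x)=c_me(mx)g(x)$ on $E^l$. Then $\sum_l|E^l|=n$. Apply the preceding steps to each $(E^l,\zeta_l)$
with $|E^l|>0$, and put
$$Z_k^j=\sum_l\sum_{i<k}z_i^j[F_l].$$
Then $\sum_jZ_k^j=U\sum_{i<k}h_i$. Properties (a) and (b) follow from (\ref{scA}), with $X^j$ the $\ell^1$ direct
sum over $l$.

For (c), write $\sum_{k<\vartheta}z_k^j[F_l]=e(l4^K\cdot)p_l$. On $J\in\D_K$ the function $p_l$ is smooth, and
$$|J||p_l'|=2\pi\Big|\sum_{k<\vartheta}z_k^j[\widetilde F_l]\Big|,\qquad
\widetilde F_l=(4^{-K}\zeta_l-l)F_l,\quad|\widetilde F_l|\le\chi_{E^l}.$$
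For fixed $y\in J$, bound $u\mapsto\sum_le(l4^Ky)p_l(u)$ at $u=y$ by (\ref{sob}), and then integrate in $y$.
The functions $e(l4^K\cdot)$ are orthogonal on $J$, so
$$\int_J|Z_\vartheta^j|^2\lesssim\sum_l\int_J\big(|p_l|^2+|J|^2|p_l'|^2\big).$$
Summing over $J$ and applying (\ref{scB}) to $F_l$ and $\widetilde F_l$, we obtain (c).
\end{proof}

\subsection{A covering functional}
For $J\in\D$ and $V\in A(J)$ define
$$\N(J,V)=|J|\,\|V\|_{A(J)}^8\av V_{2,J}.$$
Let $L\ge1$ be a constant to be chosen. Let $\tau(y)$ be the least $k$ with $|\sum_{i<k}h_i(y)|>L$, and
$\tau(y)=\infty$ if there is none. A countable family of pairs $(J,V)$ \emph{covers} a function
$u:[0,1)\to[0,\infty)$ if for a.e. $y$ with $\tau(y)<\infty$ and $u(y)>0$ it contains a pair such that
$$y\in J,\qquad k(J)\le\tau(y),\qquad|V(y)|\ge u(y).$$
Let $\Gamma(u)$ be the infimum of $\sum\N(J,V)$ over such families.

The functional $\Gamma$ is monotone, $\Gamma(tu)=t^9\Gamma(u)$, and
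$\Gamma(\max_iu_i)\le\sum_i\Gamma(u_i)$. Moreover,
\begin{equation}\label{subadd}
u\le\sum_iu_i\quad\Longrightarrow\quad\Gamma(u)^{1/10}\le\sum_i\Gamma(u_i)^{1/10}.
\end{equation}
Indeed, if $t_i>0$ and $\sum t_i=1$, then at each point $u\le u_i/t_i$ for some $i$. So
$\Gamma(u)\le\sum t_i^{-9}\Gamma(u_i)$, and we optimize in $(t_i)$.

Let $\vartheta$ be a stopping time, possibly infinite, and let $J$ run over the intervals
$I_{\vartheta(y)}(y)$ with $\vartheta(y)<\infty$. Covering by the pairs $(J,Z)$ and using the Cauchy--Schwarz
inequality, we get
\begin{equation}\label{stop}
\Gamma\big(|Z|\chi_{\{\vartheta\le\tau\}}\big)\le\Big(\sum_J|J|\|Z\|_{A(J)}^{16}\Big)^{1/2}\|Z\|_2.
\end{equation}
With $\vartheta=0$ this gives $\Gamma(|U|)\le n^{17/2}$ for the polynomials (\ref{U}). We shall improve this bound
by a small factor. While the frequencies of $U$ stay separated, the gain comes from Lemma \ref{dens}. Once
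many of them have merged, it comes from a drop of the Wiener norm.

\begin{lemma}\label{sep}
If $1\le K'\le K$ and $\Lambda$ is $4^{K'}$-separated, then
$$\Gamma\big(|U|\chi_{\{\tau\le K'\}}\big)\lesssim L^{-1/2}n^{17/2}.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{dens} to the model cut off at level $K'$. Put $\beta_j=L2^{j/64}n$. Let $\rho$ be the
first level $k\le K'$ at which $\V((X_i^j)_{i\le k})>\beta_j$ for some $j$, and $\rho=\infty$ if there is none.
By (b), $|\{\rho<\infty\}|\lesssim1/L$. Hence, by (\ref{stop}),
$$\Gamma\big(|U|\chi_{\{\rho\le\tau\}}\big)\lesssim L^{-1/2}n^{17/2}.$$

On the remaining set $\Omega=\{\tau\le K',\ \tau<\rho\}$ we have $L|U|\le\sum_j|Z_\tau^j|$. Since $\tau$ need
not be a stopping time, we use chaining. Fix $j$ and omit it from $X^j$ and $Z^j$. For $i\ge0$ let
$\vartheta_{i,0}=0$, and let $\vartheta_{i,l+1}$ be the first level $k>\vartheta_{i,l}$ such that $k\le K'$, $k<\rho$ and
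$\|X_k-X_{\vartheta_{i,l}}\|>2^{-i}\beta_j$, or $\infty$ if there is none. These are stopping times, and
$\vartheta_{i,l}=\infty$ for $l\ge8^i$ by the definition of $\rho$.

On $\Omega$ let $\pi_i$ be the largest of the $\vartheta_{i,l}$ not exceeding $\tau$. Then $\pi_0=0$, and by (a),
$|Z_\tau-Z_{\pi_i}|\le\|X_\tau-X_{\pi_i}\|\le2^{-i}\beta_j$. Thus
$$Z_\tau=\sum_{i\ge1}(Z_{\pi_i}-Z_{\pi_{i-1}}),\qquad\|X_{\pi_i}-X_{\pi_{i-1}}\|\le3\cdot2^{-i}\beta_j.$$
At each point, $(\pi_i,\pi_{i-1})$ equals one of at most $64^i$ pairs
$(\vartheta',\vartheta'')=(\vartheta_{i,l},\vartheta_{i-1,l'})$. For such a pair let $\vartheta=\max(\vartheta',\vartheta'')$ where
both times are finite and $\|X_{\vartheta'}-X_{\vartheta''}\|\le3\cdot2^{-i}\beta_j$, and let $\vartheta=\infty$ elsewhere.
This is a stopping time. Apply (\ref{stop}) to it and to $Z_{\min(\vartheta',K')}-Z_{\min(\vartheta'',K')}$.
By (a) and (c),
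$$\Gamma\big(|Z_{\pi_i}-Z_{\pi_{i-1}}|\chi_\Omega\big)\lesssim64^i(2^{-i}\beta_j)^82^{-j/4}\sqrt n
=4^{-i}2^{-j/8}L^8n^{17/2}.$$
Summing over $i$ and $j$ by (\ref{subadd}), we get $\Gamma(|U|\chi_\Omega)\lesssim L^{-1}n^{17/2}$.
\end{proof}

\begin{lemma}\label{flat}
For every $\varepsilon>0$ there is $L$, depending only on $\varepsilon$, such that
$\Gamma(|U|)\le\varepsilon n^{17/2}$ for all polynomials (\ref{U}).
\end{lemma}

\begin{proof}
Let $B\le D$ be large integers. By Lemma \ref{sep}, $\Gamma(1)\lesssim L^{-1/2}$. If $n\le D$, it follows that
$\Gamma(|U|)\le n^9\Gamma(1)\lesssim DL^{-1/2}n^{17/2}$.

Suppose $n>D$. Call the intervals $[l4^k,(l+1)4^k)$, $l\in\mathbb Z$, \emph{$k$-blocks}. For $m\in\Lambda$ let
$k(m)$ be the least $k<K$ such that the $k$-block containing $m$ has more than $D$ points of $\Lambda$, and
$k(m)=K$ if there is none. Note that $k(m)\ge1$. Order $\Lambda$ so that $k(m)$ is non-decreasing, and cut it
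into $B$ consecutive non-empty groups $\Lambda_r$ with at most $2n/B$ points each. Let
$k_r=\max_{\Lambda_r}k(m)$. Denote by $U_r$, $U_{\le r}$ and $U_{>r}$ the corresponding parts of $U$.

Given $y$, take the first $r$ with $|U_{\le r}(y)|\ge|U(y)|/3$. Then $|U_r(y)|$ or $|U_{>r}(y)|$ is also at least
$|U(y)|/3$. Hence
$$|U|\le3\max_r\max\big(|U_r|,\ |U_{>r}|\chi_{\{\tau\le k_r\}},\ |U_{\le r}|\chi_{\{k_r<\tau\}}\big).$$
For the first function, $\Gamma(|U_r|)\le(2n/B)^{17/2}$.

Each $k_r$-block contains at most $4D$ frequencies of $U_{>r}$, so these split into $8D$ sets that are
$4^{k_r}$-separated. By Lemma \ref{sep} and (\ref{subadd}),
$$\Gamma\big(|U_{>r}|\chi_{\{\tau\le k_r\}}\big)\lesssim D^{10}L^{-1/2}n^{17/2}.$$

The third function vanishes on $\{\tau<\infty\}$ unless $k_r<K$. In that case the frequencies of $U_{\le r}$ lie in
at most $n/D$ of the $k_r$-blocks $\omega$. Let $n_\omega$ be their number in $\omega$. Apply (\ref{sob}) to the part of
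$U_{\le r}$ in each block, after a modulation that moves the block to $[0,4^{k_r})$. By Parseval's identity,
$$\sum_{J\in\D_{k_r}}|J|\|U_{\le r}\|_{A(J)}\lesssim\sum_\omega\sqrt{n_\omega}\le D^{-1/2}n.$$
Since also $\|U_{\le r}\|_{A(J)}\le n$, (\ref{stop}) gives
$\Gamma(|U_{\le r}|\chi_{\{k_r<\tau\}})\lesssim D^{-1/4}n^{17/2}$.

Altogether,
$$\Gamma(|U|)\lesssim\big(B^{-15/2}+BD^{-1/4}+BD^{10}L^{-1/2}\big)n^{17/2}.$$
We choose first $B$, then $D$, and then $L$.
\end{proof}

\subsection{Proof of Theorem \ref{exp}}
Let $0\ne V\in A(Q_0)$, $\beta=\|V\|_{A(Q_0)}$ and $\alpha=\|V\|_2$. Arrange the Fourier coefficients of $V$ by
decreasing modulus, and let $V_i$, $i\ge0$, consist of the terms with ranks in $[2^i,2^{i+1})$. Then
$|V|\le\sum_i|V_i|$ a.e. By (\ref{weak}) and Parseval's identity, the coefficients of $V_i$ are
$\lesssim\min(\beta2^{-i},\alpha2^{-i/2})$. So Lemma \ref{flat} gives
$$\Gamma(|V_i|)\lesssim\varepsilon\min(\beta^92^{-i/2},\alpha^92^{4i}).$$
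Both entries equal $\beta^8\alpha$ when $2^i=\beta^2/\alpha^2$. By (\ref{subadd}),
$\Gamma(|V|)\lesssim\varepsilon\beta^8\alpha$. Hence there is an absolute constant $L$ for which
\begin{equation}\label{third}
\Gamma(|V|)\le\tfrac13\N(Q_0,V).
\end{equation}
After rescaling, the same holds for the model rooted at any inner $Q\in\D$.

For $t\ge0$ let $\Theta(t)$ be the least constant such that
$$|\{y\in Q:|V(y)|\ge1,\ h_Q^*(y)>t\}|\le\Theta(t)\N(Q,V)$$
for all $Q\in\D$ and $V\in A(Q)$. The set on the left is empty unless $\|V\|_{A(Q)}\ge1$, so $\Theta(t)\le1$ by
Chebyshev's inequality.

Take an inner $Q$ and $V\in A(Q)$. By (\ref{third}), in the model rooted at $Q$ we can cover $|V|$ by pairs
$(J,V')$ with $\sum\N(J,V')\le\frac12\N(Q,V)$. For a.e. $y$ with $|V(y)|\ge1$ and $h_Q^*(y)>t+L+1$, one of these pairs
satisfies
$$y\in J,\qquad|V'(y)|\ge1,\qquad\Big|\sum_{k(Q)\le i<k}h_i(y)\Big|\le L+1\ \text{ for all }k\le k(J).$$
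Then $h_J^*(y)>t$. Therefore $\Theta(t+L+1)\le\frac12\Theta(t)$. Iterating and taking $V=1$ completes the
proof.\qed

\section{A sparse bound with Carleson coefficients}
A family $\Sp\subset\D$ is \emph{sparse} if there are pairwise disjoint sets $E(Q)\subset Q$, $Q\in\Sp$, with
$|E(Q)|\ge|Q|/2$.

\begin{theorem}\label{sparse}
Let $1<s\le2$, let $f$ be bounded, and let $g\ge0$ be integrable on $Q_0$. There are a sparse family $\Sp$
and numbers $\lambda_Q\ge0$ such that
$$\int_{Q_0}g\,\C_{Q_0}f\lesssim\sum_{Q\in\Sp}(1+\lambda_Q)\av f_{s,Q}\,g(Q)$$
and, for every $R\in\Sp$,
\begin{align}
\sum_{Q\in\Sp,\,Q\subset R}\lambda_Q\av f_{s,Q}|Q|&\lesssim s'\av f_{s,R}|R|,\label{pack1}\\
\sum_{Q\in\Sp,\,Q\subset R}\lambda_Q\,g(Q)&\lesssim s'g(R).\label{pack2}
\end{align}
\end{theorem}

In the proof we take $Q_0=[0,1)$ and abbreviate $f_Q=\av f_{s,Q}$.

\subsection{The stopping intervals and the first packing condition}
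The \emph{stopping children} of $Q$ are the maximal inner intervals $J\subset Q$ with $f_J>4f_Q$ or
$\av g_J>4\av g_Q$. They cover at most half of $Q$; let $E(Q)$ be the rest. Starting from $Q_0$ and iterating, we
obtain a sparse family $\Sp$.

For $Q\in\Sp$ let $\Rg(Q)$ consist of the inner intervals $I\subset Q$ not contained in a stopping child.
The children of members of $\Rg(Q)$ that are not themselves in $\Rg(Q)$ will be called the \emph{exits}
of $Q$. They partition $Q$. If $J$ is in $\Rg(Q)$ or is an exit, then $f_J\le16f_Q$ and $\av g_J\le16\av g_Q$.

Choose $\xi(x)$ and a range of levels $\Delta(x)$ at which the maximum defining $\C_{Q_0}f(x)$ is attained. Put
$$G_Q(x)=\Big|\sum_{k\in\Delta(x):\,I_k(x)\in\Rg(Q)}T_k^{\xi(x)}f(x)\Big|,\qquad
\mu_Q=\frac{\int G_Q\,g}{f_Q\,g(Q)},$$
where $0/0=0$. Then
\begin{equation}\label{split}
\int g\,\C_{Q_0}f\le\sum_{Q\in\Sp}\mu_Qf_Q\,g(Q).
\end{equation}
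The \emph{model restricted to $\Rg(Q)$} is obtained by setting $a_I=0$ for $I\notin\Rg(Q)$. Let $G_Q^*$ be $\C_Qf$
computed in this model. It is constant on each exit of $Q$, and $G_Q\le G_Q^*\le\C_Rf$ on $Q$ for $R\supset Q$. So
\begin{equation}\label{exit}
\int G_Q\,g\le16\av g_Q\int_QG_Q^*.
\end{equation}
Let $E'(Q)$ be the union of the sets $E(J)$ over the stopping children $J$ of $Q$, and of the exits of level
$K$. This set fills at least half of each exit, and no point lies in more than two sets $E'(Q)$. By
(\ref{exit}) and Corollary \ref{llogl},
\begin{equation}\label{mu1}
\sum_{Q\in\Sp,\,Q\subset R}\mu_Qf_Q|Q|\le32\sum_{Q\in\Sp,\,Q\subset R}\int_{E'(Q)}\C_Rf\lesssim s'f_R|R|.
\end{equation}

\subsection{The second packing condition}
The next proof follows the Carleson--Hunt scheme of freezing frequencies and using exponential estimates (for
a recent version see \cite{FK}). The additional point is that $\xi(x)$ is the same for all $Q$, so the cost $s'$
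of choosing a frequency is paid only once.

\begin{lemma}\label{once}
There is an absolute constant $C_0$ such that for every $R\in\Sp$ and every family $\Sp'\subset\Sp$ of
subintervals of $R$,
$$\sum_{Q\in\Sp'}\mu_Q\,g(Q)\le C_0\Big(s'g(R)+\sum_{Q\in\Sp'}g(Q)\Big).$$
\end{lemma}

\begin{proof}
We may assume that $\mu_Q>0$ on $\Sp'$. Let $\Sigma=\sum_{Q\in\Sp'}g(Q)$. Put
$\widetilde S_I(\eta)=S_I(f,\eta)/f_Q$ if $I\in\Rg(Q)$ with $Q\in\Sp'$, and $\widetilde S_I=0$ for all other $I$.
Let $t_j=2^{4-j}$, so that $\widetilde S_I\le t_0$.

\smallskip\noindent{\it Step 1: lists of frequencies.}
For $j\ge1$ and $Q\in\Sp'$ let $A=2^{(j+4)s'}$ and $\phi=(f/f_Q)\chi_{\{|f|\le Af_Q\}}$. On a child of a member of
$\Rg(Q)$, the mean of $|f/f_Q-\phi|$ is at most $16^sA^{1-s}\le2^{-j}$. Apply Lemma \ref{select} to $Q,\phi,2^{-j}$,
and keep the pairs with $P\in\Rg(Q)$. They form a list ${\mathcal P}_j(Q)$ with
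\begin{equation}\label{list}
\sum_{P\in{\mathcal P}_j(Q)}|P|\le4^{j+1}A^2|Q|\le2^{12js'}|Q|.
\end{equation}
Let ${\mathcal P}_j$ be the union of these lists, and $n_j=\sum_{P\in{\mathcal P}_j}\chi_P$. If $x\in I$ and
$\widetilde S_I(\eta)>t_j$, then the sum in Lemma \ref{select} exceeds $1$. Hence
\begin{equation}\label{near}
|\eta-\eta_P|\le4n_j(x)/|I|\quad\text{for some }P\in{\mathcal P}_j\text{ with }P\supset I.
\end{equation}
For $P\in{\mathcal P}_j(Q)$ let $\Sp'_P$ consist of $Q$ and of all $Q'\in\Sp'$ contained in $P$. For $Q'\in\Sp'_P$ put
$$W_{P,Q'}=\frac{W_{P\cap Q'}(f,\eta_P,t_{j-1}f_{Q'})}{t_{j-1}f_{Q'}},$$
computed in the model restricted to $\Rg(Q')$ and extended by zero. This function is constant on each exit of $Q'$.

\smallskip\noindent{\it Step 2: a pointwise estimate.}
Fix $x\in R$. Let $k_j$ be the least $k<K$ such that $\widetilde S_{I_{k'}(x)}(\eta)>t_j$ for some $k'\le k$ and some
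$\eta$ with $|\eta-\xi(x)|\le4^k$. Let $k_j=K$ if there is none. Then $K=k_0\ge k_1\ge\cdots$. By (\ref{single}), the
levels below $\min_jk_j$ contribute nothing to $\sum_{Q\in\Sp'}G_Q(x)/f_Q$.

Consider the levels $k_j\le k<k_{j-1}$, if there are any. By (\ref{near}), some $P\in{\mathcal P}_j$ satisfies
$P\supset I_{k_j}(x)$ and $|\xi(x)-\eta_P|\le5n_j(x)4^{k_j}$. Let $\ell=\lceil\log_4(5\cdot2^jn_j(x))\rceil$. By
(\ref{single}), the first $\ell$ of these levels contribute at most $\ell t_{j-1}$, and replacing $\xi(x)$ by $\eta_P$ at the
others costs $\lesssim2^{-j}$ in total. If such other levels exist, then $|\xi(x)-\eta_P|\le4^{k_{j-1}-1}$. In that case
$\widetilde S_{I_k(x)}(\eta_P)\le t_{j-1}$ for all $k<k_{j-1}$, so after the replacement they contribute at most
$t_{j-1}\sum_{Q'\in\Sp'_P}W_{P,Q'}(x)$. Thus, on $R$,
\begin{equation}\label{point}
\sum_{Q\in\Sp'}\frac{G_Q}{f_Q}\lesssim\sum_{j\ge1}2^{-j}\Big(j+\log(1+n_j)+
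\max_{P\in{\mathcal P}_j}\sum_{Q'\in\Sp'_P}W_{P,Q'}\Big).
\end{equation}

\smallskip\noindent{\it Step 3: integration.}
By (\ref{W}) and the bound for the means of $g$ on the exits, there is an absolute constant $C_1$ such that
\begin{equation}\label{super}
\int_{P\cap Q'}\exp(cW_{P,Q'}-C_1)\,g\le\av g_{Q'}|P\cap Q'|.
\end{equation}
For $P\in{\mathcal P}_j(Q)$ set
$$\Phi_P=\chi_P\prod_{Q'\in\Sp'_P}\exp\big(cW_{P,Q'}-C_1\chi_{Q'}\big).$$
For $Q'\ne Q$ the right side of (\ref{super}) is $g(Q')$, and the factors that belong to larger intervals are constant
on $Q'$. Removing the factors one at a time, starting from the smallest intervals, we get
$\int\Phi_P\,g\le\av g_Q|P|$. Also $g(P)\le4\av g_Q|P|$. So, by (\ref{list}), the function
$u_j=n_j+\sum_{P\in{\mathcal P}_j}\Phi_P$ satisfies $\int u_jg\le5\cdot2^{12js'}\Sigma$.

The expression in parentheses in (\ref{point}) is
$$\lesssim j+\log(1+u_j)+\sum_{Q\in\Sp'}\chi_Q\lesssim js'+2^{-12js'}u_j+\sum_{Q\in\Sp'}\chi_Q.$$
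Its integral against $g$ over $R$ is $\lesssim js'g(R)+\Sigma$. Summation over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Let $\lambda_Q=\mu_Q$ if $\mu_Q>2C_0$, and $\lambda_Q=0$ otherwise. The sparse bound follows from (\ref{split}), and
(\ref{pack1}) from (\ref{mu1}). To get (\ref{pack2}), apply Lemma \ref{once} to $\Sp'=\{Q\subset R:\lambda_Q>0\}$
and absorb the last sum into the left side.
\end{proof}

\section{Proof of Theorem \ref{main}}
We collect the known weighted estimates that will be used.

\begin{prop}\label{known}
Let $1<p<\infty$ and $\sigma=w^{1-p'}$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item \cite{FS} $\|Mf\|_{L^p(v)}\lesssim p'\|f\|_{L^p(Mv)}$ for every weight $v$.
\item \cite{CR} If $0<Mf<\infty$ a.e. and $0<\delta<1$, then $[(Mf)^\delta]_{A_1}\lesssim\frac1{1-\delta}$.
\item \cite{LOP1}, \cite[Prop. 3.1]{L} If $w\in A_1$, $r=1+\frac1{4[w]_{A_1}}$ and $v=M(w^r)^{1/r}$, then
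$v\le2[w]_{A_1}w$ and
$$\|Mg\|_{L^{p'}(v^{1-p'})}\lesssim p[w]_{A_1}^{1/p'}\|g\|_{L^{p'}(\sigma)}.$$
\item \cite{HP} There is an absolute $c$ such that $\av\sigma_{r,I}\le2\av\sigma_I$ for all intervals $I$ and
$1\le r\le1+\frac1{c[\sigma]_{A_\infty}}$.
\item \cite{HL} For a sparse family $\Sp$, the operator $f\mapsto\sum_{Q\in\Sp}\av f_Q\chi_Q$ has norm at most
$c(p)[w]_{A_p}^{1/p}\big([w]_{A_\infty}^{1/p'}+[\sigma]_{A_\infty}^{1/p}\big)$ on $L^p(w)$.
\end{enumerate}
\end{prop}

By Lemma \ref{red} and duality, it suffices to estimate $\int g\,\C_{Q_0}f$ for bounded $f$ and $g\ge0$, both
supported in $Q_0$, with $\|f\|_{L^p(w)}=\|g\|_{L^{p'}(\sigma)}=1$.

\subsection{Proof of Theorem \ref{main}, part (i)}
Repeat the construction of Section 4.1, stopping only when $\av g_J>4\av g_Q$. Estimate (\ref{exit}) still
holds, so Corollary \ref{llogl} gives
$$\int g\,\C_{Q_0}f\lesssim\sum_{Q\in\Sp}\av g_Q\int_QM(f\chi_Q).$$
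Put $F=f\,(Mg)^{\frac1{p+1}}$. We have $\av g_Q\le Mg$ on $Q$, and the means $\av g_Q$ grow geometrically along
decreasing chains in $\Sp$. Hence the last sum is at most
$$\sum_{Q\in\Sp}\av g_Q^{\frac p{p+1}}\int_QMF\lesssim\int(Mg)^{\frac p{p+1}}MF.$$

From here we argue as in \cite[Section 3.1]{L}. Take $v$ from Proposition \ref{known}(iii), and let
$q=\frac{p+1}2$ and $G=\|Mg\|_{L^{p'}(v^{1-p'})}$. By part (ii) of the proposition, $M(v^{1/2})\lesssim v^{1/2}$.
H\"older's inequality, part (i), and H\"older's inequality again give
\begin{align*}
\int(Mg)^{\frac p{p+1}}MF&\le G^{\frac p{p+1}}\|MF\|_{L^q(v^{1/2})}\\
&\lesssim p'G^{\frac p{p+1}}\|F\|_{L^q(v^{1/2})}\le p'G\|f\|_{L^p(v)}.
\end{align*}
By part (iii), the right side is $\lesssim pp'[w]_{A_1}^{1/p'}[w]_{A_1}^{1/p}=pp'[w]_{A_1}$.\qed

\subsection{Proof of Theorem \ref{main}, part (ii)}
Let $q=\frac{p+1}2$, and for $Q\in\D$ put
$$\varphi_Q=\Big(\frac1{\sigma(Q)}\int_Q\Big(\frac{|f|}\sigma\Big)^q\sigma\Big)^{1/q},\qquad
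\psi_Q=\frac{g(Q)}{w(Q)}.$$
Let $\varphi^*=\max_Q\varphi_Q\chi_Q$ and $\psi^*=\max_Q\psi_Q\chi_Q$. By the weighted dyadic maximal theorem,
$\|\varphi^*\|_{L^p(\sigma)}\lesssim1$ and $\|\psi^*\|_{L^{p'}(w)}\lesssim1$.

Choose $1<s<\min(2,q)$ with $s'\lesssim[\sigma]_{A_\infty}$ so that $r=\frac{s(q-1)}{q-s}=1+\frac{q(s-1)}{q-s}$ is
admissible in Proposition \ref{known}(iv). By H\"older's inequality,
\begin{equation}\label{rh}
f_Q:=\av f_{s,Q}\le\varphi_Q\av\sigma_Q^{1/q}\av\sigma_{r,Q}^{1/q'}\le2\varphi_Q\av\sigma_Q
\le2\av{\varphi^*\sigma}_Q.
\end{equation}
Apply Theorem \ref{sparse} with this $s$. Since $\|\varphi^*\sigma\|_{L^p(w)}=\|\varphi^*\|_{L^p(\sigma)}$,
Proposition \ref{known}(v) yields
\begin{equation}\label{one}
\sum_{Q\in\Sp}f_Q\,g(Q)\lesssim[w]_{A_p}^{1/p}\big([w]_{A_\infty}^{1/p'}+[\sigma]_{A_\infty}^{1/p}\big).
\end{equation}

Next, apply (\ref{pack1}) and (\ref{rh}) to the maximal $R\in\Sp$ with $\varphi_R>t$. We get
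$$\sum_{Q\in\Sp:\,\varphi_Q>t}\lambda_Qf_Q|Q|\lesssim s'\int_{\{\varphi^*>t\}}\varphi^*\sigma.$$
Integration against $(p-1)t^{p-2}dt$ gives
$$\Sigma_1:=\sum_{Q\in\Sp}\lambda_Qf_Q|Q|\varphi_Q^{p-1}\lesssim s'\int(\varphi^*)^p\sigma\lesssim s'.$$
In the same way, (\ref{pack2}) and $g(R)\le\int_R\psi^*w$ give
$$\Sigma_2:=\sum_{Q\in\Sp}\lambda_Q\,g(Q)\psi_Q^{p'-1}\lesssim s'.$$
By (\ref{rh}), $f_Q^{1/p'}\av g_Q^{1/p}\le2[w]_{A_p}^{1/p}\varphi_Q^{1/p'}\psi_Q^{1/p}$. Consequently,
$$f_Q\,g(Q)\le2[w]_{A_p}^{1/p}\big(f_Q|Q|\varphi_Q^{p-1}\big)^{1/p}\big(g(Q)\psi_Q^{p'-1}\big)^{1/p'},$$
and by H\"older's inequality,
$$\sum_{Q\in\Sp}\lambda_Qf_Q\,g(Q)\le2[w]_{A_p}^{1/p}\Sigma_1^{1/p}\Sigma_2^{1/p'}
\lesssim[w]_{A_p}^{1/p}[\sigma]_{A_\infty}.$$
Together with (\ref{one}), this completes the proof.\qed

\section{Remarks and complements}
\subsection{$A_p$ bounds and Fourier series near $L^1$}
For $p\le p_0$, Corollary~\ref{cor} is the case $\beta=1$ of the hypothesis below.

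\begin{prop}\label{barrier}
Suppose that for some $1<p<\infty$ and $\beta>0$,
$$\|\C\|_{L^p(w)}\lesssim[w]_{A_p}^{\frac1p+\frac\beta{p-1}}\qquad(w\in A_p).$$
Then for $|F|<\infty$, $|f|\le\chi_F$ and $0<t\le{\rm e}^{-2}$,
$$\big|\{\C f>t\log^\beta(1/t)\}\big|\lesssim|F|/t.$$
\end{prop}

\begin{proof}
Let $N=\log(1/t)$ and $v=(M\chi_F+t)^{1-1/N}$. Then $v$ is comparable to $M\chi_F+t$, and
$[v]_{A_1}\lesssim N$ by Proposition \ref{known}(ii). Put $\sigma=v+N\chi_F$ and $w=\sigma^{1-p}$. For every
interval $I$ we have $\av\sigma_I\lesssim N\inf_Iv$ and $\av w_I\le(\inf_Iv)^{1-p}$. Hence
$[w]_{A_p}\lesssim N^{p-1}$. Since $w\le N^{1-p}$ on $F$, the hypothesis gives
$$\int(\C f)^pw\lesssim N^{\beta p}|F|.$$
The set $\{M\chi_F>t\}$ has measure $\lesssim|F|/t$, and outside it $w\gtrsim t^{1-p}$ a.e. It remains to apply
Chebyshev's inequality.
\end{proof}

On a fixed bounded interval, this conclusion and the $L^2$ bound give
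$\|\C f\|_{L^{1,\infty}}\lesssim|F|\log^\beta({\rm e}+1/|F|)$. The usual summation over dyadic level sets, by the
Stein--Weiss inequality \cite{SW}, then yields a.e. convergence of Fourier series in $L(\log L)^{\beta_1}$ for every
$\beta_1>\beta$.

\subsection{What remains open}
Let $\alpha_p$ be the infimum of the exponents $\alpha$ for which $\|\C\|_{L^p(w)}\lesssim[w]_{A_p}^\alpha$. We have
shown that $\alpha_p=1$ for $p\ge p_0$, and that
$$\max\Big(1,\frac1{p-1}\Big)\le\alpha_p\le\frac1p+\frac1{p-1}\qquad(1<p<p_0).$$
By Section 6.1, strict inequality on the right for a single $p<p_0$ would give a.e. convergence in
$L(\log L)^\beta$ for some $\beta<1$. As far as we know, this is open. The equality $\alpha_2=1$ would give
convergence for every $\beta>\frac12$. In the other direction, the examples of Konyagin \cite{K}, recently sharpened
by Gabdullin \cite{G}, show that convergence fails for every $\beta<\frac12$.

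\end{document}
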